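# Desingularization of the KAM tori of the N-vortex problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every non-degenerate KAM torus of the point-vortex system is followed for all time by exact solutions of the two-dimensional Euler equations. This holds in any planar domain, and in the whole plane when the total circulation is not zero. The solutions consist of N small vortex patches with analytic boundaries. They are quasi-periodic with the same frequencies as the point vortices. The number of vortices is arbitrary and no symmetry is assumed. The same theorem covers non-degenerate periodic orbits.

## 1. Introduction

### 1.1 The problem

Identify $\mathbb R^2$ with $\mathbb C$, and put $x\cdot y=\operatorname{Re}(\bar xy)$ and $x\wedge y=\operatorname{Im}(\bar xy)$. Let $\Omega$ be a domain and
$$G(x,y)=\tfrac1{2\pi}\log|x-y|+g(x,y),$$
where $g$ is real analytic on $\Omega\times\Omega$, symmetric, and harmonic in each variable. Consider
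$$\partial_t\varpi+u\cdot\nabla\varpi=0,\qquad u=i\nabla\psi,\qquad \psi(x)=\int G(x,y)\varpi(y)\,dy. \tag{1}$$
This is the Euler equation in the plane if $g=0$, and in $\Omega$ if $G$ is its hydrodynamic Green function.

Put $G_{km}=G$ for $k\ne m$, and $G_{kk}=g$. Point vortices with circulations $\Gamma_1,\dots,\Gamma_N\neq0$ move by
$$\dot p_k=X_k(p):=i\sum_m\Gamma_m\nabla_xG_{km}(p_k,p_m). \tag{2}$$
This system has Hamiltonian $\frac12\sum\Gamma_k\Gamma_mG_{km}(p_k,p_m)$ and symplectic form $\varsigma(q,\tilde q)=\sum\Gamma_k\,q_k\wedge\tilde q_k$.

Which motions of (2) are followed *for all time* by solutions of (1) with concentrated vorticity?

### 1.2 Previous results

On finite time intervals the approximation is due to Marchioro and Pulvirenti [22]. For vortices of size $\varepsilon$ it lasts for times of order $|\log\varepsilon|$ [3], and longer for nearly circular vortices [23].

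Results for all time concern special motions:

- equilibria and rigid motions [4, 15, 16];
- odd–odd quadrupoles [6];
- configurations that spread out to infinity [7, 25].

The best results for recurrent non-rigid motion are two.

- Hassainia, Hmidi and Masmoudi [11] desingularized Love's symmetric leapfrogging quartet.
- Hassainia, Hmidi and Roulley [12] desingularized periodic orbits of one vortex in a bounded simply connected domain, and configurations obtained from these by reflection.

In both, (2) reduces to one degree of freedom and the motion has one frequency. The recent constructions of leapfrogging rings [10] and oscillating dipoles [9] are also time-periodic in a moving frame.

Quasi-periodic patches have been constructed as small oscillations around a steady or uniformly rotating state. See Hmidi and Roulley [17] for the quasi-geostrophic shallow-water equations, and [2, 13, 14] for Euler.

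Khanin [18] showed in 1982 that quasi-periodic motions fill a set of positive measure in the phase space of any number of point vortices. To our knowledge, no such motion with two or more independent frequencies has been desingularized.

### 1.3 New results

Let $\omega\in\mathbb R^d$, $1\le d\le N$, satisfy $|\omega\cdot l|\ge\gamma|l|^{-\tau}$ for $l\in\mathbb Z^d\setminus\{0\}$. Write $\partial_\omega=\omega\cdot\partial_\varphi$, and $\langle\cdot\rangle$ for the mean over $\varphi\in\mathbb T^d$.

An *invariant torus* is a collision-free analytic embedding $p:\mathbb T^d\to\Omega^N$ with $\partial_\omega p=X(p)$. Its linearized operator is
$$L_0=\partial_\omega-DX(p(\varphi)).$$
It acts on functions with values in the complexification of $\mathbb R^{2N}$. Split $\{1,\dots,2N\}$ into consecutive blocks $I_1,I_2,I_3$ of sizes $d,d,2N-2d$.

**Definition.** The torus is *non-degenerate* if there is an analytic map $M:\mathbb T^d\to GL(2N,\mathbb C)$, with column blocks $M_1=\partial_\varphi p$, $M_2$, $M_3$, such that
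$$L_0M_2=M_1T_0,\qquad L_0M_3=M_3\operatorname{diag}(\mu_\alpha)_{\alpha\in I_3}.$$
Here $T_0$ is a constant invertible matrix. The $\mu_\alpha$ are constants which, with $\mu_\beta=0$ for $\beta\in I_1\cup I_2$, satisfy
$$\inf_{l\in\mathbb Z^d}|i\omega\cdot l+\mu_\alpha-\mu_\beta|>0\qquad(\alpha\in I_3,\ \beta\neq\alpha). \tag{3}$$

Note that $L_0M_1=0$ automatically. There are two main examples.

* **Kolmogorov tori** ($d=N$). These are the usual KAM tori. In analytic symplectic coordinates near the torus, the Hamiltonian is $\text{const}+\omega\cdot J+\frac12J\cdot Q(\varphi)J+O(|J|^3)$ with $\det\langle Q\rangle\ne0$. In these coordinates take $M_1=(\mathrm{Id},0)$ and $M_2=(\partial_\omega^{-1}(Q-\langle Q\rangle),\mathrm{Id})$. Then $T_0=-\langle Q\rangle$.
* **Periodic orbits** ($d=1$), stable or not, for which the multiplier $1$ has a single $2\times2$ Jordan block and the other multipliers are simple. Floquet theory gives $M$. For $N=1$ the condition says only that the period has non-zero derivative with respect to the energy.

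**Theorem 1.** *Let $p$ be a non-degenerate torus and let $K>1$. There are $C,s_*,\varepsilon_*>0$ such that for $0<\varepsilon<\varepsilon_*$ there is a closed set $\mathcal C_\varepsilon\subset[\varepsilon,K\varepsilon]^N$ with*
$$\big|[\varepsilon,K\varepsilon]^N\setminus\mathcal C_\varepsilon\big|\le C\varepsilon^{N+2}$$
*and the following property. For $(\varepsilon_1,\dots,\varepsilon_N)\in\mathcal C_\varepsilon$, equation (1) has a solution*
$$\varpi(t)=\sum_{k=1}^N\zeta_k\mathbf 1_{\Omega_k(\omega t)},\qquad \zeta_k=\frac{\Gamma_k}{\pi\varepsilon_k^2},\qquad|\Omega_k(\varphi)|=\pi\varepsilon_k^2,\qquad t\in\mathbb R,$$
*such that:*

*(i) The curve $\partial\Omega_k(\varphi)$ is parametrized by $z_k(\varphi,\theta)=p_k(\varphi)+\varepsilon_kw_k(\varphi,\theta)$. The function $w_k$ is holomorphic in the complex strip of width $s_*$ around $\mathbb T^{d+1}$, and $|w_k-e^{i\theta}|\le C\varepsilon^2$ there.*

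*(ii) The boundary particles move by $t\mapsto z_k(\omega t,\theta+c_kt)$, where $c_k=\zeta_k/2+O(\varepsilon^2)$.*

*(iii) The linearized equation for area-preserving perturbations of the boundaries is reducible to constant coefficients. The reduced operator consists of a $2d\times2d$ block with square zero, $2N-2d$ eigenvalues $\mu_\alpha+O(\varepsilon)$, and a purely imaginary diagonal part.*

Thus each boundary stays forever within $C\varepsilon^3$ of the circle of radius $\varepsilon_k$ around the corresponding point vortex.

In the plane, translation invariance makes the tori degenerate. If $\Gamma_{\rm tot}=\sum\Gamma_k\ne0$, we restrict (2) to the invariant symplectic subspace $E_0=\{\sum\Gamma_kp_k=0\}$. We then read the Definition in $E_0$, with $N-1$ in place of $N$.

**Theorem 2.** *In the plane, with $\Gamma_{\rm tot}\neq0$, Theorem 1 with conclusions (i) and (ii) holds for every torus that is non-degenerate in $E_0$.*

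The hypothesis can be met for every $N$.

**Theorem 3.** *Let $\Gamma_1,\dots,\Gamma_N\neq0$ and $\Gamma_{\rm tot}\ne0$. In every smooth bounded simply connected domain, the Euler equation has solutions made of $N$ small patches with these circulations that are quasi-periodic with $N$ independent frequencies. In the plane the same holds with $N-1$ frequencies, for $N\ge2$.*

We do not treat smooth vorticity, nonlinear stability, or normally elliptic tori with $1<d<N$. Nor do we treat drifting configurations with $\Gamma_{\rm tot}=0$, so our results do not contain [11].

### 1.4 Method

We use the strategy of Hmidi and Roulley [17]. One straightens the transport along the boundary, splits the nonlocal operator into a Fourier multiplier and a more regular kernel, and diagonalizes by a KAM iteration. A physical parameter moves the frequencies across the resonances. In [17] this parameter is the Rossby radius. Here the core vorticities $\zeta_k$ play that role.

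We build the straightening into the unknown by solving for the motion of the boundary particles. The nonlinearity is then an analytic map on a Banach algebra, and the remainder kernels are analytic. Exact identities (Lemma 3) replace the usual reversibility assumption.

Correcting a torus and its Floquet frame together is an idea from finite-dimensional KAM theory [19, 21, 24]. Starting from an accurate approximate solution, to offset negative powers of $\varepsilon$, follows [11, 12].

## 2. The linearized point-vortex equation

Put $W_0(q,\tilde q)=\langle\varsigma(q,\tilde q)\rangle$, extended bilinearly.

**Lemma 1.** *The matrix $S=W_0(M_1,M_2)$ is invertible. For analytic $f$, the equation*
$$L_0q=f+M_2\xi,\qquad \xi=-S^{-1}W_0(M_1,f),$$
*has an analytic solution $q$. It depends linearly and boundedly on $f$, with an arbitrarily small loss of analyticity width.*

*Proof.* Since (2) is Hamiltonian,
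$$\partial_\omega\varsigma(q,\tilde q)=\varsigma(L_0q,\tilde q)+\varsigma(q,L_0\tilde q).$$
Hence $\varsigma(M_1,M_1)$ is constant. Its mean vanishes by integration by parts, so it is zero. Therefore $\varsigma(M_1,M_2)$ is constant. Each entry $y$ of $\varsigma(M_1,M_3)$ satisfies $\partial_\omega y=\mu_\alpha y$ for some $\alpha\in I_3$, so it vanishes by (3). Since $\varsigma(M_1,M)$ has rank $d$, the matrix $S$ is invertible.

With $q=My$ and $\tilde f=M^{-1}f$, the equation reads
$$\partial_\omega y_1+T_0y_2=\tilde f_1,\qquad\partial_\omega y_2=\tilde f_2+\xi,\qquad(\partial_\omega+\operatorname{diag}\mu)y_3=\tilde f_3.$$
Take $\xi=-\langle\tilde f_2\rangle$ and $\langle y_2\rangle=T_0^{-1}\langle\tilde f_1\rangle$, and solve by Fourier series. The formula for $\xi$ follows from $W_0(M_1,L_0q)=0$. ∎

## 3. The equation for the boundaries

### 3.1 Norms

The parameter is $\zeta=(\zeta_1,\dots,\zeta_N)$. It ranges over the box $\mathcal Q$ corresponding to $[\varepsilon,K\varepsilon]^N$, whose sides have length $O(\varepsilon^{-2})$. All objects depend on $\zeta$ in a closed set $\mathcal O\subset\mathcal Q$. Constants never depend on $\varepsilon$ or $\mathcal O$.

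For a scalar function of $\zeta$, let $\|\cdot\|$ be its supremum plus its Lipschitz constant. Put $a_k=\varepsilon_k/\varepsilon$. Then $\|a_k^{\pm1}\|\le C$ and $\|\zeta_k^{\pm1}\|\le C\varepsilon^{\mp2}$.

For a function of $\varphi$, of $(\varphi,\theta)$, or of $(\varphi,\theta,\eta)$, with Fourier coefficients $\hat f_n$, set
$$\|f\|_s=\sum_n\|\hat f_n\|e^{s|n|},$$
where $|n|$ is the $\ell^1$ norm. This is a Banach algebra norm, invariant under complex conjugation on the real torus. Let $\|f\|_{s,2}$ be the sum of the norms of the derivatives of order at most two. Multiplying the coefficients by $O((1+|n|)^B)$ costs a factor $C\sigma^{-B}$ when $s$ is lowered to $s-\sigma$.

### 3.2 The functional

A prime denotes $\partial_\theta$. Put $z_k=p_k+\varepsilon_kw_k$ and $D_k=\partial_\omega+c_k\partial_\theta$. We want to solve $D_kz_k=u(z_k)$ for $w$ and $c\in\mathbb R^N$. Formulas without the index $k$ are read componentwise.

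Let $O_k(\varphi)$ be the interior of the curve $w_k(\varphi,\cdot)$. Call $w$ *normalized* if $|O_k(\varphi)|=\pi$ for all $k$ and $\varphi$. To *normalize* $w$ is to multiply each $w_k$ by $(\pi/|O_k|)^{1/2}$. Put
$$\Delta f=\frac{f(\theta)-f(\eta)}{e^{i\theta}-e^{i\eta}}.$$

By Stokes' formula, a patch $O$ of unit vorticity induces the velocity
$$\bar u(x)=\frac1{4\pi}\oint_{\partial O}\frac{\bar y-\bar x}{y-x}\,dy.$$
On its own boundary $w$, this velocity is $U(w)$, where
$$\overline{U(w)}(\theta)=-\frac1{4\pi}\int_0^{2\pi}e^{-i(\theta+\eta)}\,\frac{\overline{\Delta w}}{\Delta w}\,w'(\eta)\,d\eta. \tag{4}$$
Define
$$Y_k(w)=\frac i{\varepsilon_k}\sum_m\frac{\Gamma_m}\pi\int_{O_m}\big[\nabla_xG_{km}(z_k,p_m+\varepsilon_my)-\nabla_xG_{km}(p_k,p_m)\big]dy,$$
$$F_k(w,c)=D_kw_k-\zeta_kU(w_k)-Y_k(w).$$
Since $\partial_\omega p=X(p)$, a normalized $w$ satisfies
$$D_kz_k-u(z_k)=\varepsilon_kF_k(w,c). \tag{5}$$
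So we seek a normalized zero of $F$.

### 3.3 The linear operator

Let $\mathcal H$ be the space of complex-valued $\rho=(\rho_1,\dots,\rho_N)(\varphi,\theta)$ with zero $\theta$-mean. On $\mathcal H$ define
$$(\mathcal L\rho)_k=D_k\rho_k+\frac1{\varepsilon_k^2}\partial_\theta\sum_m\frac{\Gamma_m}\pi\int_0^{2\pi}G(z_k(\theta),z_m(\eta))\rho_m(\eta)\,d\eta,$$
$$W(\rho,\tilde\rho)=\Big\langle\sum_k\frac{\Gamma_ka_k^2}\pi\int_0^{2\pi}(\partial_\theta^{-1}\rho_k)\,\tilde\rho_k\,d\theta\Big\rangle.$$

Convolution with $\frac1{2\pi}\log|e^{i\theta}-1|$ has symbol $-1/(2|j|)$. Therefore
$$\mathcal L=\partial_\omega+\mathcal D(c)+\mathcal K(w).$$
Here $\mathcal D(c)$ multiplies $e^{ij\theta}$ in component $k$ by $i(c_kj-\frac{\zeta_k}2\operatorname{sgn}j)$. The operator $\mathcal K(w)$ has kernel
$$\delta_{km}\frac{\zeta_k}{2\pi}\partial_\theta\operatorname{Re}\log\Delta w_k+\frac{\Gamma_m}{\pi\varepsilon_k^2}\partial_\theta\big[G_{km}(z_k(\theta),z_m(\eta))-G_{km}(z_k(\theta),p_m)\big]. \tag{6}$$

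The modes $j=\pm1$ describe translations of the patches. For $q\in\mathbb R^{2N}$ put
$$(\iota q)_k=a_k^{-1}\,q_k\cdot e^{i\theta}.$$
Direct integration gives $W(\iota q,\iota\tilde q)=W_0(q,\tilde q)$.

We use the following basis in $\theta$.

- The *slow* vectors are the images under $\iota$ of the standard basis. They are indexed by $\alpha\in I_1\cup I_2\cup I_3$, and we set $|\alpha|=1$.
- The *fast* vectors are $e^{ij\theta}$ in component $k$, with $|j|\ge2$. They are indexed by $\alpha=(k,j)\in I_f$, and we set $|\alpha|=|j|$.

Vectors and matrices depending on $\varphi$ get the norms
$$\sum_\alpha e^{s|\alpha|}\|\rho_\alpha\|_s,\qquad\|R\|_s=\sum_{\alpha,\beta}e^{s(|\alpha|+|\beta|)}\|R_{\alpha\beta}\|_s.$$
The first is equivalent to $\|\rho\|_s$. The second is submultiplicative and bounds the action on vectors. For an integral operator, it is at most $C$ times the norm of the kernel.

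**Lemma 2.** *There are $s_0\in(0,1]$ and $\kappa_0>0$ such that the following holds for small $\varepsilon$ and $s\le s_0$. On the ball $\|w-e^{i\theta}\|_{s,2}\le\kappa_0$, the $z_k(\varphi,\cdot)$ are positively oriented Jordan curves bounding disjoint subsets of $\Omega$. The maps $U$, $Y$ and $\varepsilon^2\mathcal K$, and their first two differentials, are bounded by $C$ in $\|\cdot\|_s$ on this ball.*

*Proof.* The function $\Delta e^{ij\theta}$ is a sum of $|j|$ exponentials of degree at most $|j|+1$, with coefficients $\pm1$. Hence
$$\|\Delta w-1\|_s+\|\partial_\theta\Delta w\|_s\le C\|w-e^{i\theta}\|_{s,2}.$$
This gives the geometric assertion. It also shows that (4) and $\partial_\theta\operatorname{Re}\log\Delta w$ are convergent power series in the Banach algebra.

Expand $G_{km}(p_k(\varphi)+x,p_m(\varphi)+y)$ in powers of $x,\bar x,y,\bar y$. For small $s_0$, the coefficients of degree $n$ have norm at most $C^{n+1}$. Moreover,
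$$\int_{O_m}y^a\bar y^b\,dy=\frac1{2i(b+1)}\int_0^{2\pi}w_m^a\bar w_m^{b+1}w_m'\,d\eta.$$
So $Y$ and the second term of (6) are also convergent power series. Every term in the bracket defining $Y$ contains a factor $\varepsilon_k$ or $\varepsilon_m$. Every term in the differentiated bracket in (6) contains $\varepsilon_k\varepsilon_m$. Both series are therefore bounded uniformly in $\varepsilon$, and so are their differentials. ∎

## 4. Exact identities

Let $dF$ be the differential in $w$. Put $F^\perp=F\wedge w'$. For $\alpha\in I_1$ write $\partial_\alpha=\partial/\partial\varphi_\alpha$ and
$$V_\alpha=a^{-1}\,\partial_\alpha z\wedge w'.$$
Let $V=V(w)$ be the block with these $d$ columns.

**Lemma 3.** *Let $w$ be normalized and in the ball of Lemma 2.*

*(a) If $\rho=h\wedge w'$ has zero $\theta$-mean, then $dF[h]\wedge w'=\mathcal L\rho-h\wedge F'$.*

*(b) For real $\chi(\varphi,\theta)$, we have $dF[\chi w']=(D\chi)w'+\chi F'$.*

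*(c) $F^\perp$ and $V_\alpha$ belong to $\mathcal H$, and $\mathcal LV_\alpha=\varepsilon\,\partial_\alpha F\wedge w'+a^{-1}\partial_\alpha z\wedge F'$.*

*(d) $W(\mathcal L\rho,\tilde\rho)=-W(\rho,\mathcal L\tilde\rho)$.*

*(e) $W(V,V)=0$ and $W(V,F^\perp)=0$.*

*Proof.* Put $E=Dz-u(z)$. Since $\nabla\psi\cdot y=y\wedge u$,
$$E\wedge z'=Dz\wedge z'+\partial_\theta[\psi(z)]=\partial_\omega z\wedge z'+\partial_\theta[\psi(z)]. \tag{7}$$

(a) The direction $h$ is tangent to a family of normalized curves, so we may differentiate (5). Let $\delta z_k=\varepsilon_kh_k$. The variation of $\psi$ is the continuous single-layer potential
$$\delta\psi(x)=\sum_m\frac{\Gamma_m}\pi\int G(x,z_m)\rho_m\,d\eta.$$
Varying the first equality in (7) gives
$$\begin{aligned}\delta E\wedge z'+E\wedge\delta z'&=D\delta z\wedge z'+Dz\wedge\delta z'+\partial_\theta[\delta z\wedge u(z)+\delta\psi(z)]\\&=D(\delta z\wedge z')+\partial_\theta[\delta\psi(z)]-\partial_\theta(\delta z\wedge E).\end{aligned}$$
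Thus $\delta E\wedge z'=D(\delta z\wedge z')+\partial_\theta[\delta\psi(z)]-\delta z\wedge E'$. Divide by $\varepsilon_k^2$.

(b) The map $\mathcal V=\zeta U+Y$ commutes with reparametrizations of the curves. Hence $d\mathcal V[\chi w']=\chi\,\mathcal V(w)'$, which gives the formula.

(c) We have $\int\partial_\alpha z_k\wedge z_k'\,d\theta=\partial_\alpha|\Omega_k|=0$. Together with (7), this gives the zero means. The map $z\mapsto E$ commutes with translations in $\varphi$, so $dF[a^{-1}\partial_\alpha z]=\varepsilon\partial_\alpha F$. Now apply (a).

(d) Integrate by parts and use the symmetry of $\Gamma_k\Gamma_mG(z_k(\theta),z_m(\eta))$.

(e) Fix one curve $z=z_k$ and put
$$v_\alpha=\partial_\alpha z\wedge z',\quad f_\alpha=\partial_\theta^{-1}v_\alpha,\quad \ell=\tfrac12z\wedge z',\quad\ell_\alpha=\tfrac12z\wedge\partial_\alpha z,\quad A=\partial_\alpha z\wedge\partial_\beta z.$$
Then
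$$v_\alpha=\partial_\alpha\ell-\ell_\alpha',\qquad A=\partial_\alpha\ell_\beta-\partial_\beta\ell_\alpha,\qquad\ell A=\ell_\beta v_\alpha-\ell_\alpha v_\beta.$$
The last identity comes from the relation $v_\beta\partial_\alpha z-v_\alpha\partial_\beta z+Az'=0$ among three plane vectors.

The first two identities show that $\Theta=A+\partial_\alpha f_\beta-\partial_\beta f_\alpha$ is independent of $\theta$ and has zero $\varphi$-mean. Integration by parts over $(\varphi,\theta)$ gives
$$\iint f_\alpha v_\beta=\iint(\ell_\beta v_\alpha-\ell\,\partial_\beta f_\alpha).$$
The left side is antisymmetric in $\alpha,\beta$. Hence
$$2\iint f_\alpha v_\beta=\iint\ell\,\Theta=\pi\varepsilon_k^2\int\Theta\,d\varphi=0.$$
This proves $W(V,V)=0$.

By (7), $F_k^\perp=\varepsilon^{-1}\sum_\beta\omega_\beta V_{\beta,k}+\varepsilon_k^{-2}\partial_\theta[\psi(z_k)]$. So $W(V_\alpha,F^\perp)$ is a constant multiple of the $\varphi$-mean of
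$$\sum_k\zeta_k\int\psi(z_k)\,\partial_\alpha z_k\wedge z_k'\,d\theta=\partial_\alpha\Big(\frac12\int\psi\varpi\,dx\Big).$$
That mean is zero. ∎

## 5. An approximate solution

In this section $\mathcal O=\mathcal Q$. The symbol $O(\cdot)$ refers to $\|\cdot\|_s$, where $s>0$ is independent of $\varepsilon$ and is lowered finitely many times. Such bounds may therefore be differentiated.

The field $u_k(x)=i\sum_m\Gamma_m\nabla_xG_{km}(x,p_m)$ is antiholomorphic near $p_k$. Write
$$u_k(p_k+x)=X_k(p)+b_k(\varphi)\bar x+O(\bar x^2).$$

**Proposition 4.** *There are a normalized $w$ and a vector $c=\zeta/2+O(\varepsilon^2)$ such that $F(w,c)=O(\varepsilon^8)$ and*
$$w_k=q_k(\varphi)+(1+i\nu_k(\varphi))e^{i\theta}+\frac{2ib_k}{\zeta_k}e^{-i\theta}+O(\varepsilon^3), \tag{8}$$
*with $q_k,\nu_k=O(\varepsilon^2)$ and $\nu_k$ real. In the slow–fast decomposition, and in the matrix norm,*
$$\mathcal L=L_0\oplus\big(\partial_\omega+\mathcal D(c)\big)+O(\varepsilon). \tag{9}$$

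*Proof.* Formula (4) gives $U(e^{i\theta})=\frac i2e^{i\theta}$. For $f=\sum f_je^{ij\theta}$, the $\eta$-mean of $\Delta f$ is $\sum_{j\ge1}f_je^{i(j-1)\theta}$. Differentiating (4) therefore gives
$$dU(e^{i\theta})[f]=\frac i2\sum_{j\ge1}f_je^{ij\theta}-\frac i2\sum_{j\ge2}\bar f_je^{i(2-j)\theta}.$$
Hence the operator $\mathcal Af:=\frac12f'-dU(e^{i\theta})[f]$ is
$$\mathcal Af=\frac i2\sum_{j\le-1}jf_je^{ij\theta}+\frac i2\sum_{j\ge2}\big[(j-1)f_je^{ij\theta}+\bar f_je^{i(2-j)\theta}\big].$$
Solving first for $j\ge2$ and then for $j\le-1$, we can write any $F$ as
$$F=-\mathcal Af+m_0(\varphi)+m_1(\varphi)e^{i\theta},\qquad f_0=f_1=0, \tag{10}$$
with $f,m_0,m_1$ bounded by $C\|F\|_s$.

Suppose that $w=e^{i\theta}+O(\varepsilon^2)$ is normalized, $c=\zeta/2+O(\varepsilon^2)$, and $F=O(\varepsilon^n)$. We make three corrections.

*Shape ($n\ge0$).* Replace $w$ by $w+f/\zeta$, with $f$ from (10). By Lemma 2, $F$ changes by $\mathcal Af+O(\varepsilon^{n+2})$. Since $f_1=0$, the areas change by $O(\varepsilon^{n+4})$. Normalizing then changes $F$ by $O(\varepsilon^{n+2})$. Now
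$$F=m_0+m_1e^{i\theta}+O(\varepsilon^{n+2}).$$

*Position ($n\ge2$).* We have
$$F^\perp=\iota(am_0)+\operatorname{Re}m_1+O(\varepsilon^{n+2}),\qquad V=\iota M_1+O(\varepsilon^2).$$
By Lemma 3(c) and (e), both $\operatorname{Re}m_1$ and $W_0(M_1,am_0)$ are $O(\varepsilon^{n+2})$. Taking real parts in Lemma 1, we find an $\mathbb R^{2N}$-valued $q=O(\varepsilon^n)$ with
$$L_0q=-am_0+O(\varepsilon^{n+2}).$$
Replace $w$ by $w+q/a$. This translates the $k$-th patch by $\varepsilon q_k$, and changes neither $U$ nor the areas. By Taylor's formula, $Y$ changes by $a^{-1}DX(p)q+O(\varepsilon^{n+1})$. So $F$ changes by $a^{-1}L_0q+O(\varepsilon^{n+1})$, and now
$$F=(\operatorname{Im}m_1)\,w'+O(\varepsilon^{n+1}).$$

*Phase ($n\ge2$).* Solve $\partial_\omega\nu+\hat c=-\operatorname{Im}m_1$ for a real function $\nu(\varphi)$ and a real constant $\hat c$, both $O(\varepsilon^n)$. Replace $c$ by $c+\hat c$, and $w$ by $w(\varphi,\theta+\nu(\varphi))$. The Taylor series in $\nu$ converges after lowering $s$. The new error is $F+(\partial_\omega\nu+\hat c)w'$, evaluated at $\theta+\nu$. It is $O(\varepsilon^{n+1})$.

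Start from $w=e^{i\theta}$ and $c=\zeta/2$. By the mean value property,
$$F_k=-\varepsilon_k^{-1}\big[u_k(p_k+\varepsilon_ke^{i\theta})-u_k(p_k)\big]=-b_ke^{-i\theta}+O(\varepsilon).$$
This function has only negative $\theta$-modes. So in (10), $m_0=m_1=0$ and $f=2ibe^{-i\theta}+O(\varepsilon)$. The shape correction with $n=0$ gives $F=O(\varepsilon^2)$ and the form (8). Now apply all three corrections for $n=2,\dots,7$. They preserve (8) and give $F=O(\varepsilon^8)$.

It remains to prove (9). Since $\Delta e^{-i\theta}=-e^{-i(\theta+\eta)}$ and $\nu$ is real, (8) shows that the kernel (6) equals
$$-\frac{\delta_{km}}\pi\operatorname{Re}\big(b_ke^{-i(\theta+\eta)}\big)+\frac{\Gamma_ma_m}{\pi a_k}(ie^{i\theta}\cdot\nabla_x)(e^{i\eta}\cdot\nabla_y)G_{km}(p_k,p_m)+O(\varepsilon).$$
The displayed terms annihilate the fast modes. They send $\iota q$ to $-\iota(DX(p)q)$, because
$$(DX(p)q)_k=b_k\bar q_k+i\sum_m\Gamma_m\nabla_x(q_m\cdot\nabla_y)G_{km}(p_k,p_m).$$
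Finally, $\mathcal D(c)=\pm i(c_k-\zeta_k/2)=O(\varepsilon^2)$ on the slow modes. ∎

## 6. The iteration

Subscripts $1$ and $2$ on matrices and vectors refer to the blocks $I_1$ and $I_2$. For a matrix, a single subscript denotes a block of columns.

A *state* of width $s$ on $\mathcal O$ is a tuple $(w,c,\Phi,T,r)$ such that:

- $w$ is normalized and $c\in\mathbb R^N$;
- $\Phi(\varphi)$ is a matrix with $\|\Phi-\mathrm{Id}\|_s<\infty$ and $\Phi_1=V(w)$;
- $T$ is a complex $d\times d$ matrix, and $r=(r_\alpha)_{\alpha\in I_3\cup I_f}$ is a complex sequence.

The quantities $c,T,r$ depend only on $\zeta$. The *size* of the state is
$$\|w-e^{i\theta}\|_{s,2}+\|c-\zeta/2\|+\|\Phi-M\oplus\mathrm{Id}\|_s+\|T-T_0\|+\sup_\alpha\|r_\alpha\|.$$
Put
$$\lambda_\alpha=\begin{cases}0,&\alpha\in I_1\cup I_2,\\ \mu_\alpha+r_\alpha,&\alpha\in I_3,\\ i\big(c_kj-\frac{\zeta_k}2\operatorname{sgn}j\big)+r_\alpha,&\alpha=(k,j)\in I_f.\end{cases}$$
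Let $\mathcal N$ be the matrix with diagonal $(\lambda_\alpha)$, with block $\mathcal N_{12}=T$, and with no other entries. Set
$$\mathcal R=\mathcal L\Phi-\Phi\mathcal N,$$
where $\mathcal L$ acts on columns. Then
$$\mathcal L(\Phi y)=\Phi(\partial_\omega+\mathcal N)y+\mathcal Ry. \tag{11}$$
The state is *$\delta$-accurate* if
$$\|\mathcal R\|_s\le\delta,\qquad\|F(w,c)\|_s\le\varepsilon^6\delta^2.$$

**Proposition 5.** *There are constants $\kappa\in(0,1)$ and $C_1,B\ge1$ with the following property. Let $0<\sigma<s\le s_0$. Suppose a state of width $s$ on $\mathcal O$ has size at most $\kappa$ and is $\delta$-accurate, where $C_1\sigma^{-B}\delta^{1/2}\le\kappa$. Then there is a closed set $\mathcal O_+\subset\mathcal O$ with*
$$|\mathcal O\setminus\mathcal O_+|\le C_1\sigma\,\varepsilon^{-2(N-1)},$$
*and on it a $\delta_+$-accurate state of width $s-\sigma$, where $\delta_+=C_1\sigma^{-B}\delta^{3/2}$. In the norms defining the size, $(\Phi,T,r)$ changes by at most $C_1\sigma^{-B}\delta$, and $(w,c)$ by at most $C_1\sigma^{-B}\varepsilon^4\delta^2$.*

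*Proof.* We write $f\lesssim x$ if $\|f\|_{s'}\le C\sigma^{-B'}x$, for some constants $C,B'$. The width $s'$ is lowered by a fixed small fraction of $\sigma$ at each of a bounded number of operations. We fix $\kappa$ small first and choose $C_1,B$ last. The smallness hypothesis then keeps every intermediate $w$ in the ball of Lemma 2.

For small $\kappa$, Neumann series bound $\Phi^{-1}-\mathrm{Id}$. They also bound the inverse of $W(V,\Phi_2)=S+O(\kappa)$. By Lemma 3(c),
$$\mathcal LV\lesssim\varepsilon^6\delta^2. \tag{12}$$

**Step 1: small divisors.** Let $\mathcal O_+$ be the set of $\zeta\in\mathcal O$ at which
$$|i\omega\cdot l+\lambda_\alpha-\lambda_\beta|\ge\frac\sigma{(|l|+|\alpha|+|\beta|)^{d+3}},\qquad|\omega\cdot l+c_kj|\ge\frac\sigma{(|l|+|j|)^{d+3}}. \tag{13}$$
We require this for all $l\in\mathbb Z^d$, all $\alpha\neq\beta$ of which at least one is fast, all $k$, and all $j\neq0$.

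Define $\mathbf m_\alpha\in\mathbb Z^N$ to be $0$ for slow $\alpha$. For $\alpha=(k,j)$, let it be $j-\operatorname{sgn}j$ times the $k$-th unit vector. For each pair in (13), $\mathbf m=\mathbf m_\alpha-\mathbf m_\beta$ is non-zero. The function
$$\operatorname{Im}(\lambda_\alpha-\lambda_\beta)-\tfrac12\mathbf m\cdot\zeta$$
has Lipschitz constant at most $6\kappa|\mathbf m|_\infty$. Indeed, that constant is at most $\kappa(|j-j'|+2)$ for two fast modes $j,j'$ of the same patch, and at most $\kappa(|\alpha|+|\beta|+2)$ otherwise.

Take $\kappa\le1/24$, and choose $k$ with $|\mathbf m_k|=|\mathbf m|_\infty$. Along lines parallel to the $\zeta_k$-axis, the difference quotients of $\operatorname{Im}(\lambda_\alpha-\lambda_\beta)$ then have modulus at least $1/4$. The same holds for $c_kj$.

So on each such line, a given inequality in (13) fails on a set of diameter at most eight times its right side. The right sides sum to at most $C\sigma$. Fubini's theorem gives the measure estimate.

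There are two other kinds of divisor.

- If $\alpha\ne\beta$ are both slow and one lies in $I_3$, then (3) bounds the divisor below by a constant, for small $\kappa$.
- If $\alpha=\beta$, or if both lie in $I_1\cup I_2$, the divisor is $i\omega\cdot l$. It vanishes only for $l=0$.

The Lipschitz constant of $\lambda_\alpha$ is at most $C|\alpha|$. Hence on $\mathcal O_+$ the reciprocal of every non-zero divisor has norm at most $C\sigma^{-2}$ times a fixed power of its indices. Division by these divisors therefore preserves estimates of the form $\lesssim$.

**Step 2: correcting the frame.** Put $R=\Phi^{-1}\mathcal R$. Let $R^\circ$ be $R$ with its first column block replaced by zero. By (12), $R-R^\circ\lesssim\delta^2$.

Define a constant matrix $Z$ by
$$Z_{12}=\langle R_{12}\rangle,\qquad Z_{22}=\langle R_{22}\rangle,\qquad Z_{\alpha\alpha}=\langle R_{\alpha\alpha}\rangle\quad(\alpha\in I_3\cup I_f),$$
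with all other entries zero. We solve
$$\partial_\omega\Psi+\mathcal N\Psi-\Psi\mathcal N=Z-R^\circ,\qquad\Psi_1=0.$$
Since $\Psi_1=0$, the operator acting on the column with index $\beta$ is $\partial_\omega+\mathcal N-\lambda_\beta$. It is triangular: we solve the rows in $I_2$ before those in $I_1$, taking $\langle\Psi_{22}\rangle=0$. The matrix $Z$ removes exactly the coefficients whose divisor is zero. Thus $\Psi,Z\lesssim\delta$.

Put $\tilde\Phi=\Phi(\mathrm{Id}+\Psi)$. Then $\tilde\Phi_1=V$, and (11) gives
$$\mathcal L\tilde\Phi-\tilde\Phi(\mathcal N+Z)=\Phi\,(R-R^\circ+R\Psi-\Psi Z)\lesssim\delta^2. \tag{14}$$

The block $Z_{22}$ is not allowed in the normal form, so we must show that it is negligible. The second column block of (14) reads
$$\mathcal L\tilde\Phi_2-V(T+Z_{12})-\tilde\Phi_2Z_{22}\lesssim\delta^2.$$
Apply $W(V,\cdot)$. The first term contributes $\lesssim\delta^2$, by Lemma 3(d) and (12). The second contributes zero, by Lemma 3(e). The matrix $W(V,\tilde\Phi_2)=S+O(\kappa)$ has a bounded inverse. Hence $Z_{22}\lesssim\delta^2$.

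Let $\tilde{\mathcal N}$ be $\mathcal N+Z$ with the block $Z_{22}$ deleted. Then
$$\mathcal L\tilde\Phi-\tilde\Phi\tilde{\mathcal N}\lesssim\delta^2. \tag{15}$$
Set $T_+=T+Z_{12}$ and $r_{+,\alpha}=r_\alpha+Z_{\alpha\alpha}$.

**Step 3: correcting the curves.** As in Lemma 1, using the invertibility of $T$, solve
$$(\partial_\omega+\mathcal N)y=-\Phi^{-1}F^\perp+\xi,$$
where $\xi$ is a constant vector supported in $I_2$. The divisors are those of Step 1 with $\beta\in I_1$. So $y,\xi\lesssim\varepsilon^6\delta^2$. By (11),
$$\mathcal L(\Phi y)+F^\perp=\Phi_2\xi+\mathcal Ry.$$
Apply $W(V,\cdot)$ and use Lemma 3(d) and (e):
$$W(V,\Phi_2)\xi=-W(\mathcal LV,\Phi y)-W(V,\mathcal Ry).$$
Hence $\xi\lesssim\varepsilon^6\delta^3$. Both $\mathcal L$ and $F^\perp$ are real. So the function $\rho=\operatorname{Re}(\Phi y)\in\mathcal H$ satisfies
$$\rho\lesssim\varepsilon^6\delta^2,\qquad\mathcal L\rho+F^\perp\lesssim\varepsilon^6\delta^3. \tag{16}$$

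Let $\mathbf n=-i/\overline{w'}$. Then $\mathbf n\wedge w'=1$ and $\mathbf n\cdot w'=0$. By Lemma 3(a),
$$F+dF[\rho\mathbf n]=\big(F^\perp+\mathcal L\rho-\rho\,\mathbf n\wedge F'\big)\mathbf n+t\,w',$$
where $t=(F+dF[\rho\mathbf n])\cdot w'/|w'|^2$ is real. Since $c$ and $\zeta$ are $O(\varepsilon^{-2})$, we have $t\lesssim\varepsilon^4\delta^2$.

Use (13) to solve $D\chi+\hat c=-t$ for a real function $\chi$ and a real constant $\hat c$. Put $h=\rho\mathbf n+\chi w'$. Then $h,\chi,\hat c\lesssim\varepsilon^4\delta^2$. Lemma 3(b) and Taylor's formula give
$$F(w+h,c+\hat c)=\big(F^\perp+\mathcal L\rho-\rho\,\mathbf n\wedge F'\big)\mathbf n+\chi F'+\hat ch'+\mathcal E,$$
where $\mathcal E\lesssim\varepsilon^{-2}(\varepsilon^4\delta^2)^2$ by Lemma 2. By (16), the whole right side is $\lesssim\varepsilon^6\delta^3$.

Since $h\wedge w'=\rho$ has zero mean, the curve $w+h$ encloses the area $\pi+\frac12\int h\wedge h'\,d\theta$. Normalizing therefore changes it by $\lesssim\varepsilon^8\delta^4$, and changes $F$ by $\lesssim\varepsilon^6\delta^4$. Let $w_+$ be the normalized curve and $c_+=c+\hat c$. Then
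$$F(w_+,c_+)\lesssim\varepsilon^6\delta^3,\qquad w_+-w\lesssim\varepsilon^4\delta^2. \tag{17}$$

**Step 4: the new state.** We have
$$\mathcal L_+=\mathcal L+\hat c\,\partial_\theta+\mathcal K(w_+)-\mathcal K(w).$$
Let $\Lambda$ be the part of $\hat c\,\partial_\theta$ acting on the fast modes. By Lemma 2 and (17), $\mathcal L_+-\mathcal L-\Lambda\lesssim\delta^2$ in the matrix norm.

The normal form defined by $(c_+,T_+,r_+)$ is $\mathcal N_+=\tilde{\mathcal N}+\Lambda$. The operator $\Lambda$ is diagonal, with entries of norm at most $|\alpha|\,\|\hat c\|$. Hence
$$[\Lambda,\tilde\Phi]=[\Lambda,\tilde\Phi-\mathrm{Id}]\lesssim\delta^2.$$
Together with (15), this gives $\mathcal L_+\tilde\Phi-\tilde\Phi\mathcal N_+\lesssim\delta^2$.

Let $\Phi_+$ be $\tilde\Phi$ with its first column block replaced by $V(w_+)$. The first column block of $\mathcal R_+$ is $\mathcal L_+V(w_+)$, which is $\lesssim\delta^2$ by Lemma 3(c) and (17). In the other columns, the replacement only adds the term $(V(w)-V(w_+))T_+\lesssim\delta^2$. Thus $\mathcal R_+\lesssim\delta^2$.

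With (17), this shows that the new state is $\delta_+$-accurate for large $C_1$ and $B$. The bounds on the increments were obtained in Steps 2 and 3. ∎

## 7. Proofs of Theorems 1 and 2

**Proof of Theorem 1.** Take $(w,c)$ from Proposition 4, with $T=T_0$ and $r=0$. Let $\Phi$ be $M\oplus\mathrm{Id}$ with its first column block replaced by $V(w)=\iota M_1+O(\varepsilon^2)$. This is a state on $\mathcal Q$, of some width $2s_*\le s_0$ and of size $O(\varepsilon^2)$. By (9) and Lemma 3(c), it is $\delta_0$-accurate with $\delta_0=C\varepsilon$.

Apply Proposition 5 repeatedly with $\sigma_n=s_*2^{-n-1}$. If $\delta_n\le4^{-Bn}\delta_0$, then for small $\varepsilon$
$$C_1\sigma_n^{-B}\delta_n^{1/2}\le C\delta_0^{1/2}\le\min(\kappa,4^{-B}).$$
So $\delta_{n+1}\le4^{-B(n+1)}\delta_0$. The increments sum to $O(\varepsilon)$, and those of $(w,c)$ sum to $O(\varepsilon^6)$. The size therefore stays below $\kappa$, and the induction continues indefinitely.

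On $\mathcal O_\infty=\bigcap\mathcal O_n$, the states converge at width $s_*$. The limit has $w$ normalized and satisfies
$$F(w,c)=0,\qquad\mathcal L\Phi=\Phi\mathcal N.$$

We have $|\mathcal Q\setminus\mathcal O_\infty|\le C\varepsilon^{-2(N-1)}$. The map from $\zeta$ to the radii has Jacobian $O(\varepsilon^{3N})$. So the image $\mathcal C_\varepsilon$ of $\mathcal O_\infty$ satisfies the stated measure bound.

By (5), each path $t\mapsto z_k(\omega t,\theta+c_kt)$ is a trajectory of the velocity generated by the patches. Hence the patches are transported by that velocity, and they solve (1). This proves (i) and (ii).

By Lemma 3(a), $\mathcal L$ is the linearized operator for the normal displacement of the boundaries. By (11), $\Phi$ conjugates it to $\partial_\omega+\mathcal N$.

Let $\phi$ be the column of $\Phi$ with fast index $\alpha=(k,j)$. Then $\mathcal L\phi=\lambda_\alpha\phi$ and $\mathcal L\bar\phi=\bar\lambda_\alpha\bar\phi$. Lemma 3(d) gives $(\lambda_\alpha+\bar\lambda_\alpha)W(\phi,\bar\phi)=0$. For small $\varepsilon$,
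$$W(\phi,\bar\phi)=\frac{2\Gamma_ka_k^2}{ij}+O(\varepsilon e^{-s_*|j|})\ne0.$$
So $\lambda_\alpha$ is purely imaginary, which proves (iii). ∎

The map sending $\varphi$ to the centroids of the patches is $C^1$-close to $p$, so it is an embedding. The solution therefore has exactly $d$ independent frequencies.

**Proof of Theorem 2.** Replace $g=0$ by $g(x,y)=\varkappa\operatorname{Re}(xy)$, with $\varkappa$ real. This kernel is symmetric and harmonic in each variable. It adds the uniform velocity $i\varkappa\bar P$, where $P=\int x\varpi\,dx$ in (1) and $P=\sum\Gamma_kp_k$ in (2).

The point-vortex dynamics on $E_0$ is unchanged. The two uniform translations in the directions $e^{\pm i\pi/4}$ span a complement of $E_0$. They are eigenvectors of the new $L_0$, with eigenvalues $\mp\varkappa\Gamma_{\rm tot}$. Add them to $M_3$. For a large fixed $\varkappa$, condition (3) holds, so Theorem 1 applies to the modified equation.

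The Biot–Savart kernel is odd. Hence the resulting solution satisfies
$$\dot P=\int u\varpi\,dx=i\varkappa\Gamma_{\rm tot}\bar P,\qquad\text{so}\qquad \ddot P=\varkappa^2\Gamma_{\rm tot}^2P.$$
Since $P$ is bounded on $\mathbb R$, it vanishes identically. The added velocity is therefore zero, and the solution solves the Euler equation. ∎

## 8. Proof of Theorem 3

By Theorems 1 and 2, it suffices to find a Kolmogorov torus of (2), taken in $E_0$ in the planar case. Hierarchical tori of this kind go back to Khanin [18]; see also [8] for two vortices in a domain. We include a proof because we need the non-degeneracy. We use Kolmogorov's theorem with its standard polynomial threshold [1, 5, 20].

**Kolmogorov's theorem.** *Given $n$ and $\tau'$, there is an exponent $b$ such that the following holds for all $\Lambda\ge2$. Let $h(J)$ and $f(J,\varphi)$ be real analytic on $|J-J_0|<1/\Lambda$, $|\operatorname{Im}\varphi|<1/\Lambda$, with $n$ degrees of freedom. Suppose that*
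$$|h|\le\Lambda,\qquad|h''(J_0)^{-1}|\le\Lambda,\qquad|h'(J_0)\cdot l|\ge\Lambda^{-1}|l|^{-\tau'}\ \ (l\neq0),\qquad|f|\le\Lambda^{-b}.$$
*Then $h+f$ has a Kolmogorov torus with frequency $h'(J_0)$.*

**Lemma 6.** *Let $\Gamma_1+\Gamma_2\neq0$. If the system with circulations $(\Gamma_1+\Gamma_2,\Gamma_3,\dots)$ has a Kolmogorov torus, then so does the system with circulations $(\Gamma_1,\Gamma_2,\Gamma_3,\dots)$.*

*Proof.* Let $x$ consist of the centre of vorticity of the first two vortices and the positions of the others. The symplectic form is that of the merged system in $x$, plus a multiple of the area form in $p_1-p_2$.

Let $(A,\vartheta)$ be action–angle variables for $p_1-p_2$. Then $r=\sqrt A$ is proportional to $|p_1-p_2|$. Up to a constant, the Hamiltonian is
$$H=\beta\log A+H_0(x)+r^2H_1(x,r,\vartheta),\qquad\beta=\Gamma_1\Gamma_2/4\pi.$$
Here $H_0$ is the merged Hamiltonian, and $H_1$ is analytic near $r=0$. The term linear in $r$ vanishes by the choice of the centre. Fix a large integer $L$.

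*Averaging in $\vartheta$.* For $m\ge2$, the Hamiltonian flow of $r^{m+2}\chi(x,\vartheta)$ is analytic in $(x,r,\vartheta)$. Its time-one map changes $H$ by $\pm\beta r^m\partial_\vartheta\chi+O(r^{m+1})$. Using these maps for $m=2,\dots,L-1$, we make $H$ independent of $\vartheta$ up to $O(r^L)$.

*Birkhoff normal form.* Write $x=(J,\varphi)$ in the coordinates of the given torus, which has dimension $d$ and frequency $\omega$. We remove the $\varphi$-dependence degree by degree in $(J,r)$, starting at degree two. For this we use generators $J^ar^j\chi(\varphi)$ and invert $\partial_\omega$. Only $j\neq1$ occurs, so the flows are analytic. They preserve $r$. We obtain
$$H=\beta\log A+h(J,r)+O\big((|J|+|r|)^L\big),$$
where, up to a constant,
$$h=\omega\cdot J+\tfrac12J\cdot\langle Q\rangle J+O(|J|^3)+O(r^2)$$
is a polynomial.

*Choice of a torus.* For small $A_0=r_0^2$, solve $\partial_Jh(J_0,r_0)=\omega$, with $J_0=O(A_0)$. At $(J_0,A_0)$ the integrable part has frequency $(\omega,\nu)$. Here $\nu=\beta/A_0+O(1)$ depends continuously on $A_0$. The Hessian is
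$$\begin{pmatrix}\langle Q\rangle+o(1)&O(1)\\O(1)&-\beta A_0^{-2}(1+o(1))\end{pmatrix},$$
and its inverse is bounded.

Put $\tau'=\tau+d+2$. The set of $\nu\in\mathbb R$ for which $|\omega\cdot l+\nu j|<\gamma(|l|+|j|)^{-\tau'}$ for some $(l,j)\ne0$ has finite measure. So $(\omega,\nu)$ is Diophantine with these fixed constants for some arbitrarily small $A_0$.

Apply Kolmogorov's theorem with $\Lambda=C/A_0$. Its exponent $b$ does not depend on $L$, so we may take $L>2b$. The remainder is $O(A_0^{L/2})$, which is below $\Lambda^{-b}$ for small $A_0$. ∎

Order the circulations so that those with the sign of $\Gamma_{\rm tot}$ come first. Then no partial sum vanishes. By Lemma 6 and induction, only the base cases remain.

*Two vortices in the plane.* The Hamiltonian on $E_0$ is $\beta\log A$ plus a constant. Every orbit is a Kolmogorov torus.

*One vortex in a smooth bounded simply connected domain.* Let $f$ be a conformal map onto the unit disc, and put $\mathsf r=(1-|f|^2)/|f'|$. The Hamiltonian is $-\frac{\Gamma_{\rm tot}^2}{4\pi}\log\mathsf r$. The function $\mathsf r$ is smooth up to the boundary, where it vanishes with non-zero gradient.

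For small $t>0$, the level set $\{\mathsf r=t\}$ is therefore a periodic orbit of bounded length, traversed at speed comparable to $1/t$. The period tends to zero with $t$, so the frequency is a non-constant analytic function of the action. Any orbit at which its derivative is non-zero is a Kolmogorov torus. This proves Theorem 3. ∎
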